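# Soergel bimodules, the full twist and the Hilbert scheme of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the derived trace and the Drinfeld center of the type $A$ Soergel category with categories of sheaves on $\mathrm{Hilb}^n(\mathbb C^2)$, in such a way that the full twist becomes $\mathcal O(1)$. Jucys–Murphy braids become direct images of line bundles on the dg flag Hilbert scheme, as predicted by Gorsky, Neguț and Rasmussen. We also show that the monoidal functor in their main conjecture does not exist for $n\ge3$. Both results come from a monoidal equivalence between complexes of Soergel bimodules and a quotient of the derived category of a framed Steinberg variety.

## 1. Introduction

### 1.1. Traces and twists

The cocenter of the Hecke algebra of $S_n$ is the space of symmetric functions of degree $n$, and the full twist acts on it diagonally in the Schur basis. Gorsky, Hogancamp and Wedrich [GHW] lifted this picture to the category $\mathcal H=\mathrm{Ch}^b(\mathrm{SBim}_n)$. Their derived trace $\mathrm{Tr}(\mathcal H)$ receives an invariant of braid closures in the solid torus and carries an action of the full twist $\mathrm{FT}$. Following [GNR], they expected the trace and the center of $\mathcal H$ to be categories of sheaves on $\mathrm{Hilb}=\mathrm{Hilb}^n(\mathbb C^2)$, with $\mathrm{FT}$ acting as the operator $\nabla$ of Macdonald theory. We prove this expectation.

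The torus $T=(\mathbb C^*)^2$ acts on $\mathrm{Hilb}$, with $x,y$ of weights $q,t$. Morphisms in $\mathcal H$ have only two gradings, so we regrade:
$$\text{weight }q^it^j,\ \text{cohomological degree }k\quad\rightsquigarrow\quad\text{bidegree }(2i-2j,\;2j+k).\tag{1.1}$$
Take the $T$-equivariant perfect complexes on $\mathrm{Hilb}$, with their full $R\mathrm{Hom}$ complexes graded by (1.1). Let $\mathcal D$ be the completion of this category under cones and summands. Let $\mathcal D_0\subset\mathcal D$ be generated by the complexes supported on $\mathrm{Hilb}_0$, the locus of subschemes lying set-theoretically on the line $y=0$.

We write $\mathcal T$ for the tautological bundle, $\mathcal O(1)=\det\mathcal T$, and $\mathcal P$ for the Procesi bundle. Let $\nu\colon\mathrm{FHilb}\to\mathrm{Hilb}$ be the dg flag Hilbert scheme of [GNR], with tautological line bundles $\mathcal L_i$. The Jucys–Murphy braids are $L_1=\mathbf 1$ and $L_{i+1}=\sigma_iL_i\sigma_i$, so that $\mathrm{FT}=L_1\cdots L_n$.

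**Theorem 1.1.** *There is an equivalence $\mathcal F\colon\mathrm{Tr}(\mathcal H)\to\mathcal D_0$ with the following properties, where $\mathcal F(M)$ abbreviates $\mathcal F(\mathrm{Tr}\,M)$.*

*(a) It intertwines the action of $\mathrm{FT}$ with the functor $-\otimes\mathcal O(1)$.*

*(b) For all $\lambda\in\mathbb Z^n$ we have $\mathcal F(L_1^{\lambda_1}\cdots L_n^{\lambda_n})\simeq\nu_*(\mathcal L_1^{\lambda_1}\cdots\mathcal L_n^{\lambda_n})$. Moreover, $\mathcal F(\mathbf 1)\simeq\mathcal P_0:=\mathcal P\otimes_{\mathbb C[y_1,\dots,y_n]}\mathbb C$.*

*(c) Naturally in $M\in\mathcal H$, the termwise Hochschild cohomology of $M$ is*
$$\mathrm{HH}^i(M)\simeq R\Gamma\big(\mathcal F(M)\otimes\wedge^i\mathcal T^\vee\big)(2i).$$
*For a braid $M$ this computes the Khovanov–Rozansky homology of its closure.*

**Theorem 1.2.** *There is an equivalence $\mathcal G\colon\mathcal D\to\mathcal Z(\mathcal H)$ onto the derived Drinfeld center such that $\mathcal G(\mathcal O(k))\simeq\mathrm{FT}^k$ for all $k$, and*
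$$\mathrm{Hom}(\mathbf 1,\mathcal G(\mathcal E)\star M)\simeq R\Gamma(\mathcal E\otimes\mathcal F(M)).$$
*In particular, the powers of the full twist generate the center.*

We do not claim that $\mathcal G$ is monoidal.

**Remark 1.3.** Under Haiman's identification of $K^T(\mathrm{Hilb})$ with symmetric functions, tensoring with $\mathcal O(1)$ is $\nabla$ [Ha2]. The Schur objects of [GHW] correspond to the indecomposable summands of $\mathcal P_0$. The skyscraper sheaf at a monomial ideal $I_\mu$ gives an object of $\mathrm{Tr}(\mathcal H)$ on which $\mathrm{FT}$ acts by the shift $\prod_{(i,j)\in\mu}q^it^j$.

**Example 1.4.** For $n=2$, the sign component of $\mathcal P_0$ is the restriction of $\mathcal O(1)$ to the Hilbert scheme of the line $y=0$. There $\mathcal O(1)$ is trivialized by $1\wedge x$, so $\mathrm{FT}$ shifts this object by $(-2)$. This recovers the formula $\wedge^2\mapsto\wedge^2(-2)$ of [GHW, §1.3].

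### 1.2. The flag Hilbert scheme conjecture

The main conjecture of [GNR] asserts that there is a fully faithful monoidal functor $\iota^*$ from equivariant complexes on $\mathrm{FHilb}$ to $K^b(\mathrm{SBim}_n)$, with $\iota^*\mathcal L_i=L_i$. It was meant to explain the formulas in Theorem 1.1. These formulas hold, but the category generated by the Jucys–Murphy braids is not commutative.

**Theorem 1.5.** *Let $n\ge3$ and $K=\mathrm{Cone}(x_2-x_3\colon\mathbf 1(-2)\to\mathbf 1)$. There is a distinguished triangle $L_3L_2^{-1}K\to N\to\mathbf 1$ with*
$$L_2\star N\not\simeq N\star L_2 .$$
*Moreover, no exact monoidal functor $\iota^*\colon\mathrm{Perf}^T(\mathrm{FHilb})\to K^b(\mathrm{SBim}_n)$ that respects gradings and sends $\mathcal L_i$ to $L_i$ is full. Hence [GNR, Conjecture 1.1] is false.*

Here "full" only means that images of morphisms span the morphism spaces after the regrading (1.1). No higher coherence is required of $\iota^*$.

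### 1.3. A coherent model for Soergel bimodules

Let $V=\mathbb C^n$, $G=GL(V)$ and $\mathfrak g=\mathrm{Lie}\,G$. Let $Z$ be the variety of tuples $(X,v,F,F')$, where $v\in V$ and $F,F'$ are complete flags preserved by $X\in\mathfrak g$. The category $\mathcal A=D^b\mathrm{Coh}^{G\times\mathbb C^*}(Z)$ is monoidal under convolution.

A point in the singular support of a sheaf on $Z$ includes a second matrix $Y$. Call $(X,Y,v)$ *stable* if $\mathbb C\langle X,Y\rangle v=V$. Let $\mathcal I\subset\mathcal A$ consist of the objects whose singular support has no stable point.

**Theorem 1.6.** *The subcategory $\mathcal I$ is a two-sided ideal, and there is a monoidal equivalence $\mathcal H\simeq\mathcal A/\mathcal I$. It sends $L_i$ to the $i$-th tautological line bundle on the diagonal.*

Since $Z$ is the product of $V$ with the Steinberg variety, we obtain a monoidal functor from the coherent affine Hecke category to $\mathcal H$. This is the coherent form of the flattening functor conjectured by Elias [El]; see also [GN].

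### 1.4. Comparison with earlier work

Ho and Li [HL] proved the formality conjecture of [GHW] and deduced an equivalence between $\mathrm{Tr}(\mathcal H)$ and sheaves on $\mathrm{Hilb}$, together with a version of Theorem 1.1(c). They construct it from the endomorphism algebra of a generator. As far as we know, the action of the full twist under their equivalence has not been determined. They announce a comparison of the center with $\mathrm{Hilb}$ for a later paper.

The geometric picture we use is due to Oblomkov and Rozansky [OR1, OR2]. They attach two-periodic complexes on $\mathrm{Hilb}$ to braids, compatibly with the full twist, through a category of stable matrix factorizations. The category $\mathcal A/\mathcal I$ is a graded variant of theirs. In [OR3] they identify an additive subcategory with Soergel bimodules and compare the resulting link homologies. What we add is the determination of the entire monoidal category, of its trace with the action of $\mathrm{FT}$, and of its center, together with Theorem 1.5. Our proofs do not use their comparison theorems or the formality theorem of [HL].

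Tolmachov [Tol] constructed a flattening functor on perfect complexes. The loop space in Section 5 comes from [BNP], and the Koszul duality from [MR].

### 1.5. Organization of the paper

Section 2 collects facts about traces and Hilbert schemes. In Section 3 we embed $\mathcal H$ in $\mathcal A$, and in Section 4 we prove Theorem 1.6. Sections 5, 6 and 7 prove Theorems 1.1, 1.2 and 1.5.

## 2. Facts about traces and Hilbert schemes

### 2.1. Conventions

We work over $\mathbb C$. Bidegrees are (internal, cohomological), and $(1)$ lowers the internal degree. Our dg categories are pretriangulated and idempotent complete, and we treat them as stable $\infty$-categories linear over graded vector spaces. We write $\mathrm{Hom}^*$ for the bigraded cohomology of $\mathrm{Hom}$. Functors on sheaves are derived. Generation allows shifts, cones and summands.

Put $R=\mathbb C[x_1,\dots,x_n]$, $B_i=R\otimes_{R^{s_i}}R(1)$ and $\sigma_i=(\underline{B_i}\to R(1))$. Let $\Delta_w,\nabla_w$ be the positive and negative lifts of $w\in S_n$. The $\nabla_w$ give a semiorthogonal decomposition of $\mathcal H$, and by [LW]
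$$\mathrm{Hom}^*(\Delta_v,\nabla_w)=\delta_{vw}R.\tag{2.1}$$
An additive (monoidal) functor from $\mathrm{SBim}_n$ to a stable (monoidal) category extends uniquely to $\mathcal H$; see [LMRSW].

### 2.2. Traces and centers

We use the definitions
$$\mathrm{Tr}(\mathcal H)=\mathcal H\otimes_{\mathcal H\otimes\mathcal H^{\rm rev}}\mathcal H,\qquad\mathcal Z(\mathcal H)=\mathrm{Fun}_{\mathcal H\otimes\mathcal H^{\rm rev}}(\mathcal H,\mathcal H).$$
The functor from $\mathrm{SBim}_n$ to the homotopy category of $\mathrm{Tr}(\mathcal H)$ is trace-like, so it factors through the underived horizontal trace $\mathrm{Tr}_0$. The algebra $\mathrm{End}(\mathrm{Tr}\,\mathbf 1)$ is the Hochschild complex of $\mathcal H$ [GKRV, Theorem 3.8.5]. We need two results of [GHW, §8 and Theorem 1.3].

**(T1)** For each Soergel bimodule $M$, the object $\mathrm{Tr}_0M$ is a summand of a finite sum of internal shifts of $\mathrm{Tr}_0\mathbf 1$.

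**(T2)** $\mathrm{End}^*(\mathrm{Tr}\,\mathbf 1)=\mathrm{HH}_*(R)\rtimes S_n$. The subalgebra $\mathrm{HH}_*(R)=R\otimes\wedge(\theta_1,\dots,\theta_n)$ is induced by $R=\mathrm{End}(\mathbf 1)$, and $\deg\theta_i=(2,-1)$.

By (T1), $\mathrm{Tr}\,\mathbf 1$ generates $\mathrm{Tr}(\mathcal H)$, which is therefore the completed trace of [GHW].

**Lemma 2.1.** *An exact monoidal functor $\Phi\colon\mathcal H\to\mathcal Q$ that induces an isomorphism $R\to\mathrm{End}^*_{\mathcal Q}(\mathbf 1)$ is fully faithful.*

*Proof.* By duality it suffices to show that $\mathrm{Hom}^*(\mathbf 1,M)\to\mathrm{Hom}^*(\mathbf 1,\Phi M)$ is bijective for Soergel bimodules $M$. A morphism $\mathrm{Tr}_0M\to\mathrm{Tr}_0M'$ is represented by some $f\colon M\star P\to P\star M'$. Let it send $u\colon\mathbf 1\to\Phi M$ to the composite
$$\mathbf 1\to\Phi(P^\vee\star P)\xrightarrow{u}\Phi(P^\vee\star M\star P)\xrightarrow{f}\Phi(P^\vee\star P\star M')\to\Phi M'.$$
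Since $\mathrm{SBim}_n$ is pivotal, morphisms slide around the closed $P$-loop. Thus $\mathrm{Hom}^*(\mathbf 1,\Phi-)$ is a functor on $\mathrm{Tr}_0$. The same holds for $\Phi=\mathrm{id}$, and our map is natural on $\mathrm{Tr}_0$. It is bijective on $\mathrm{Tr}_0\mathbf 1$, hence everywhere by (T1). ∎

**Lemma 2.2.** *Any two central structures on $\mathrm{FT}$ are equivalent.*

*Proof.* Since $\mathrm{FT}$ is invertible, they differ by a monoidal automorphism of $\mathrm{id}_{\mathcal H}$. This is determined by its restriction to the ordinary category $\mathrm{SBim}_n$. It acts on $B_i$ by a scalar, which equals $1$ by naturality with respect to $B_i\to R(1)$. ∎

### 2.3. The Hilbert scheme

Let $E=\mathfrak g\oplus V$, with points $e=(X,v)$. Write points of $E^*=\mathfrak g\oplus V^*$ as $p=(Y,j)$. The moment map $\mu=[X,Y]+vj$ is characterized by $\mathrm{tr}(a\mu)=\langle p,a\cdot e\rangle$ for $a\in\mathfrak g$. Its Koszul algebra is
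$$\mathcal S=\mathbb C[E]\otimes\mathrm{Sym}(E)\otimes\wedge(\mathfrak g),\qquad d\zeta=-\mu,$$
where $\zeta$ denotes the odd generators. Under (1.1), the entries of $X,v,Y,j,\zeta$ have bidegrees $(2,0)$, $(0,0)$, $(-2,2)$, $(0,2)$, $(0,1)$.

On the stable locus $\mu$ is a submersion, and $\mu^{-1}(0)^{\rm st}/G=\mathrm{Hilb}$, with $V$ descending to $\mathcal T$ [Na]. So a $G$-equivariant bigraded dg $\mathcal S$-module restricts to an object of $\mathrm{Ind}\,\mathcal D$. The restriction vanishes if the cohomology of the module has unstable support.

We use the following theorems.

**(H1)** The isospectral Hilbert scheme $X_n$ is normal and Cohen–Macaulay, and its structure sheaf pushes forward to $\mathcal P$. We have $R\mathrm{End}(\mathcal P)=\mathbb C[\mathbf x,\mathbf y]\rtimes S_n$, and $R\mathrm{Hom}(\mathcal P,-)$ is a derived equivalence with modules over this algebra [Ha1, Ha2, BKR].

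**(H2)** The bundle $\wedge^i\mathcal T\cong\mathrm{Hom}_{S_n}(\wedge^i\mathbb C^n,\mathcal P)$ is an equivariant summand of $\mathcal P$; see [Gi, §1.5].

**Lemma 2.3.** *The object $\mathcal P_0$ is a sheaf and generates $\mathcal D_0$. The space $\mathrm{Hom}^*(\mathcal P,\mathcal P_0)=R\rtimes S_n$ lies in cohomological degree zero, and $\mathrm{End}^*(\mathcal P_0)\cong(R\rtimes S_n)\otimes\wedge(\theta_1,\dots,\theta_n)$ as bigraded spaces.*

*Proof.* Since $\dim\mathrm{Hilb}_0=n$, the $y_i$ form a regular sequence on $X_n$, so $\mathcal P_0$ is a sheaf. Under (H1) it becomes $R\rtimes S_n$, with $\mathbf y$ acting by zero. Complexes supported on $\mathrm{Hilb}_0$ become complexes whose cohomology is $\mathbf y$-nilpotent. These are generated by $R\rtimes S_n$, which has finite global dimension. The Koszul resolution in $\mathbf y$ computes the endomorphisms. ∎

### 2.4. The flag Hilbert scheme

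Write flags as $V=F_0\supset\dots\supset F_n=0$, and put $\mathcal L_i=F_{i-1}/F_i$. Let $\mathrm{Fl}$ be the flag variety and $B$ the stabilizer of a fixed flag, with Lie algebra $\mathfrak b\supset\mathfrak n$. Put $E_B=\mathfrak b\oplus V$.

The dg scheme $\mathrm{FHilb}=\mathrm{FHilb}_n$ is the derived zero locus of $[X,Y]\in\mathfrak n$ in the smooth variety
$$\mathbb F_n=(\mathfrak b\times\mathfrak n\times V)^{\rm st}/B.$$
Its Koszul algebra is $\mathcal S'=\mathbb C[E_B]\otimes\mathrm{Sym}(E/E_B)\otimes\wedge(\mathfrak g/\mathfrak b)$. The quotient map $\mathcal S\to\mathcal S'$ defines $\nu$.

**Lemma 2.4.** *(a) We have $H^*(\mathbb F_n,\mathcal O)=R$ and $H^*(\mathbb F_n,\wedge^k\mathfrak n^*)=0$ for $k>0$. Hence $H^*(\mathrm{FHilb},\mathcal O)=R$.*

*(b) For $n\ge3$ we have $H^*(\mathrm{FHilb},\mathcal L_2\mathcal L_3^{-1})\cong H^*(\mathrm{FHilb},\mathcal L_2)$.*

*Proof.* We use the tower of [GNR]. Let $\mathcal T_m$ be the rank $m$ tautological bundle on $\mathbb F_m$. By stability the map
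$$(X-x_{m+1},Y,v)\colon q\mathcal T_m\oplus t\mathcal T_m\oplus\mathcal O\to\mathcal T_m$$
on $\mathbb F_m\times\mathbb A^1$ is onto. Its kernel $\mathcal E$ has rank $m+1$ and determinant $(qt)^m\det\mathcal T_m$. An extension of a stable triple by a line $\mathcal L_{m+1}$ is a map $\mathcal E\to\mathcal L_{m+1}$, and it is stable exactly when this map is nonzero. So $\mathbb F_{m+1}$ is the $\mathbb P^m$-bundle of quotient lines of $\mathcal E$.

The new equations form a map $qt\mathcal T_m\to\mathcal L_{m+1}$. Their Koszul complex has terms $\wedge^k(qt\mathcal T_m)\otimes\mathcal L_{m+1}^{-k}[k]$ for $0\le k\le m$. The terms with $k>0$ have zero direct image, and (a) follows by induction. After twisting by $\mathcal L_{m+1}^{-1}$ only $k=m$ survives, with direct image $(qt)^m\det\mathcal T_m\otimes\det\mathcal E^{-1}=\mathcal O$. Thus both sides of (b) equal $H^*(\mathrm{FHilb}_2,\mathcal L_2)[x_3,\dots,x_n]$. ∎

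**Lemma 2.5.** $\nu_*\mathcal O\simeq\mathcal P_0$.

*Proof.* Consider the Koszul complex of $[X,Y]\in\mathfrak n$ on $G\times^B(\mathfrak b\times\mathfrak b)$. By Ginzburg's theorem on the dg resolution [Gi], its direct image in $\mathfrak g^2\times\mathbb C^{2n}$ is, equivariantly, the structure sheaf of the normalized isospectral commuting variety. Adjoin $v$, pass to the stable locus and divide by $G$. By normality we get $\mathcal O_{X_n}$.

Now take the derived fiber at $\mathbf y=0$. It follows that $\nu_*\mathcal O$ and $\mathcal P_0$ have the same direct image under the closed embedding $\mathrm{Hilb}\to(\mathfrak g^2\times V)^{\rm st}/G$. Since $\mathcal P_0$ is a sheaf, they are isomorphic. ∎

## 3. Soergel bimodules on the Steinberg variety

### 3.1. Convolution

Let $\pi\colon\widetilde E=G\times^BE_B\to E$ be the natural map, and put $\mathcal X=E/G$ and $\mathcal Y=\widetilde E/G$. All sheaves on these stacks are graded, with $X$ in degree $2$. The fiber product $Z=\widetilde E\times_E\widetilde E$ has the expected dimension, so it has no derived structure.

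The diagonal $\delta$ gives a monoidal functor $\delta_*\colon\mathrm{Perf}(\mathcal Y)\to\mathcal A$. We write $\mathcal L_i$ for $\delta_*\mathcal L_i$, and $x_i$ for the eigenvalue of $X$ on $\mathcal L_i$. Convolution is linear over $\mathrm{Rep}\,G$, so representations of $G$ give central objects of $\mathcal A$.

Let $E^\circ\subset E$ be the locus where $v$ is cyclic for $X$. There $V=\mathbb C[x]/(f)$, and an invariant flag is an ordered factorization of $f$. So over $E^\circ$ the map $\mathcal Y\to\mathcal X$ is $\mathrm{Spec}\,R\to\mathrm{Spec}\,R^{S_n}$. Restriction gives a monoidal functor
$$r\colon\mathcal A\to D^b(R\otimes_{R^{S_n}}R\text{-gmod}).$$

### 3.2. The braid group

Let $Z_w\subset Z$ be the closure of the locus where the flags are in relative position $w$. It is an integral variety that meets the preimage of $E^\circ$. Put $\mathcal N_w=\mathcal O_{Z_w}(\ell(w))$.

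Let $\pi_i\colon\widetilde E\to\widetilde E_i$ forget $F_i$, and put $Z^i=\widetilde E\times_{\widetilde E_i}\widetilde E$ and $\mathcal B_i=\mathcal O_{Z^i}(1)$. Then $r(\mathcal B_i)=B_i$. The object $\mathcal B_i$ is the kernel of $\pi_i^*\pi_{i*}(1)$. It is self-dual up to an internal shift, because $\pi_i$ is proper with $G$-equivariantly trivial relative dualizing complex.

Locally $Z^i$ has the equation $s\,(x_i-x'_{i+1})=0$. Here primes refer to $F'$, and $s$ is the natural map $\mathcal L_{i+1}\to\mathcal L'_i$. The two components are the diagonal and $Z_{s_i}$, and they meet along the divisor $x_i=x_{i+1}$ of the diagonal. The ideal of the diagonal in $Z^i$ is therefore
$$\mathcal J_i=\mathcal L_{i+1}\star\mathcal O_{Z_{s_i}}\star\mathcal L_i^{-1},\tag{3.1}$$
and we have short exact sequences
$$\mathbf 1(-1)\to\mathcal B_i\to\mathcal N_{s_i},\qquad\mathcal J_i(1)\to\mathcal B_i\to\mathbf 1(1).$$

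By [Ri, BR], $\mathcal J_i(1)$ is inverse to $\mathcal N_{s_i}$, and $\mathcal N_v\star\mathcal N_w\cong\mathcal N_{vw}$ when lengths add. These are identities between sheaves on $\widetilde E\times\widetilde E$, so they hold on $Z$. We obtain triangles
$$\begin{aligned}&\mathcal N_w(-1)\to\mathcal B_i\star\mathcal N_w\to\mathcal N_{s_iw}&&(s_iw>w),\\&\mathcal N_{s_iw}\to\mathcal B_i\star\mathcal N_w\to\mathcal N_w(1)&&(s_iw<w).\end{aligned}\tag{3.2}$$

### 3.3. The embedding

Results like the following two are familiar from Kostant restriction; compare [Do].

**Lemma 3.1.** *We have $\mathrm{End}^*_{\mathcal A}(\mathbf 1)=R$, and $\mathrm{Hom}^*_{\mathcal A}(\mathbf 1,\mathcal N_w)=0$ for $w\ne1$.*

*Proof.* Let $\mathcal B=\mathcal B_{i_1}\star\dots\star\mathcal B_{i_k}$ with distinct indices and $k\ge0$. We first show that $\mathrm{Hom}^*(\mathbf 1,\mathcal B)$ is a subquotient of $R(-k)$.

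Fix the first flag, and call the weights of $\mathfrak n$ positive. The slice of $Z$ is cut out in $E_B\times\mathrm{Fl}$ by a regular section of the bundle $\mathfrak g/\mathfrak b$. Compute $B$-cohomology with the Chevalley complex, and Ext groups with the change of rings spectral sequence on the big cell. This exhibits $\mathrm{Hom}^*(\mathbf 1,\mathcal B)$ as a subquotient of the weight zero part of
$$\wedge\mathfrak n^*\otimes\mathrm{Sym}(\mathfrak g/\mathfrak b)\otimes\mathrm{Ext}^*_{E_B\times\mathrm{Fl}}(\mathcal O_{E_B},\mathcal B).$$

The Bott–Samelson variety $S$ of our word embeds in $\mathrm{Fl}$. Let $\Theta_1,\dots,\Theta_k$ be the relative tangent bundles of its tower of projective lines. At the base point, $\Theta_m$ has weight $-\alpha_{i_m}$. The object $\mathcal B$ arises from $\mathcal O_{E_B\times S}$ by imposing successively $k$ equations with values in the $\Theta_m$. It is therefore filtered by the objects
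$$\mathcal O_{E_B\times S}\otimes\bigotimes_{m\in J}\big(\Theta_m^{-1}(-2)[1]\big)(k),\qquad J\subset\{1,\dots,k\}.$$
Also, if $Q$ is the normal space to $S$ at the base point, then
$$\mathrm{Ext}^*(\mathcal O_{E_B},\mathcal O_{E_B\times S})=\mathbb C[E_B]\otimes\wedge(Q[-1])\otimes\bigotimes_m\Theta_m[-1].$$
Functions of positive degree in $v$ have nonzero central character and do not contribute. All other weights that occur are sums of negative roots. Weight zero forces $J=\{1,\dots,k\}$ and leaves exactly $R(-k)$, in cohomological degree zero.

It follows that the inclusion of sheaves $\mathbf 1(-k)\to\mathcal B$ induces an isomorphism on $\mathrm{Hom}^*(\mathbf 1,-)$. Its cokernel is filtered by shifts of the $\mathcal N_u$, one for each nonempty subword $u$. Induction on $k$ proves the lemma when $w$ is a product of distinct simple reflections.

These products include all elements of minimal length in their conjugacy classes. By [GP, Theorem 3.2.9], any $w$ reaches such an element by moves $w\mapsto sws$ that do not increase length. If the length is unchanged, then $\mathcal N_w$ and $\mathcal N_{sws}$ are conjugate, so they have the same $\mathrm{Hom}^*(\mathbf 1,-)$. Otherwise put $u=sws$. Then $\mathcal N_w$ is conjugate to $\mathcal N_s^2\star\mathcal N_u$, which by (3.2) is built from $\mathcal N_u$ and $\mathcal N_{su}$. Both $u$ and $su$ are nontrivial and shorter than $w$, so induction on length applies. ∎

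**Proposition 3.2.** *There is a fully faithful monoidal functor $\Phi\colon\mathcal H\to\mathcal A$ with $\Phi(B_i)=\mathcal B_i$ and $r\Phi\cong\mathrm{id}$ on $\mathrm{SBim}_n$. It satisfies $\mathcal L_{i+1}\cong\Phi(\sigma_i)\star\mathcal L_i\star\Phi(\sigma_i)$.*

*Proof.* By (3.2), any product $\mathcal B$ of the $\mathcal B_i$ is a sheaf filtered by internal shifts of the $\mathcal N_w$. By Lemma 3.1, $\mathrm{Hom}^*(\mathbf 1,\mathcal B)$ lies in cohomological degree zero and is free over $R$. Its graded rank is the multiplicity of $\mathcal N_1$. The triangles (3.2) also hold for $B_i$ and $\nabla_w$ in $\mathcal H$. So by (2.1), $\mathrm{Hom}(R,r\mathcal B)$ has the same graded rank.

A section of $\mathcal N_w$ that vanishes over $E^\circ$ is zero. Hence $r$ is injective on $\mathrm{Hom}(\mathbf 1,\mathcal B)$, and therefore bijective. By duality, the full additive subcategory of $\mathcal A$ generated by the products $\mathcal B$ is an ordinary category, and $r$ identifies it monoidally with $\mathrm{SBim}_n$. The inverse extends to $\Phi$. Finally $\Phi(\sigma_i)=\mathcal J_i(1)$, so the last assertion is (3.1). ∎

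## 4. The stable quotient

### 4.1. Singular support

Let $U_0$ be the derived zero fiber of a map $f$ from a smooth variety $U$ to a vector space. The singular support $SS(N)$ of a coherent complex $N$ on $U_0$ is a closed conical subset of
$$\{(u,p): f(u)=0,\ df_u^*p=0\}.$$
Locally it is the support of $\mathrm{Ext}^*(N,N)$ over the ring of cohomology operators, so it contains the support of every $\mathrm{Ext}^*(N',N)$. We use the estimates of [AG, Proposition 7.1.3]. Under quasi-smooth pullback, singular support lies in the image under the map on covectors. Under proper pushforward, it lies in the projection of the preimage.

Present $Z$ as the zero fiber of $\pi(z)-\pi(z')$ on $\widetilde E^2$. Its covectors are the $p=(Y,0)\in E^*$ with $Y\in\mathfrak n_F\cap\mathfrak n_{F'}$ and $[X,Y]=0$. This is the matrix $Y$ of Section 1.3.

**Lemma 4.1.** *The subcategory $\mathcal I$ is a two-sided ideal. It is killed by $r$, and it contains the cone of $v\colon\mathbf 1\to\mathcal L_1$.*

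*Proof.* The triple fiber product has equations $\pi(z_1)-\pi(z_2)$ and $\pi(z_2)-\pi(z_3)$. Its map to $Z\times Z$ is the identity on covectors, and its projection $p_{13}$ induces $p\mapsto(p,p)$. So if $(z_1,z_3,p)\in SS(A\star A')$, there is $z_2$ with $(z_1,z_2,p)\in SS(A)$ and $(z_2,z_3,p)\in SS(A')$. All three points have the same $(X,Y,v)$, so $\mathcal I$ is an ideal.

Over $E^\circ$ every triple is stable, so $r(\mathcal I)=0$. The cone of $v$ is supported where $v\in F_1$. Since $X$ and $Y$ preserve $F_1$, such triples are unstable. ∎

Let $\mathcal Q=\mathcal A/\mathcal I$. It is monoidal and linear over $\mathrm{Rep}\,G$.

**Lemma 4.2.** $\mathrm{End}^*_{\mathcal Q}(\mathbf 1)=R$.

*Proof.* The scheme $Z$ is also the zero locus in $\widetilde E\times\mathrm{Fl}$ of the section $X$ of $\mathfrak g/\mathfrak b_{F'}$. The total space of the dual bundle is
$$\mathbb M=\{(X,Y,v,F,F'):X\in\mathfrak b_F,\ Y\in\mathfrak n_{F'}\}.$$
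Koszul duality identifies $\mathcal A$ with equivariant graded factorizations of $\mathrm{tr}(XY)$ on $\mathbb M$, and turns singular support into support [Hi], [To, Theorem 2.3.3 and Proposition 2.3.9]. So morphisms in $\mathcal Q$ are computed on $\mathbb M^{\rm st}$.

The unit becomes $\mathcal O_D$ with zero differential, where $D=\{F=F'\}$. We have $D^{\rm st}/G=\mathbb F_n$, with normal bundle $\mathfrak g/\mathfrak b=\mathfrak n^*$. Morphisms between factorizations with zero differential are the abutment of a spectral sequence that starts from the ordinary Ext groups [ADS, §2]. Hence $\mathrm{End}^*_{\mathcal Q}(\mathbf 1)$ is a subquotient of $\bigoplus_kH^*(\mathbb F_n,\wedge^k\mathfrak n^*)$, which is $R$ by Lemma 2.4(a). On the other hand, $R$ injects into it, because $r$ factors through $\mathcal Q$. ∎

### 4.2. Proof of Theorem 1.6

By Lemmas 2.1 and 4.2, the composite $\mathcal H\to\mathcal A\to\mathcal Q$ is fully faithful. By Lemma 4.1, $\mathcal L_1\cong\mathbf 1$ in $\mathcal Q$. Proposition 3.2 then gives $\mathcal L_i\cong\Phi(L_i)$ for all $i$. So the image is a thick subcategory containing every $\mathcal L^\lambda\star\mathcal N_w$.

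These objects generate $\mathcal A$. Indeed, stratify $Z$ by relative position. Modulo $G$, each stratum is a vector space modulo a connected solvable group. Its derived category is generated by the characters of that group, which are the restrictions of the $\mathcal L^\lambda$. Induction on the support finishes the proof. ∎

From now on we identify $\mathcal H$ with $\mathcal Q$. The central object $\det V=\mathcal L_1\cdots\mathcal L_n$ becomes $\mathrm{FT}$, with the central structure that is unique by Lemma 2.2.

## 5. The trace

### 5.1. The loop space

The loop space of $\mathcal X$ is $\mathfrak L/G$, where $\mathfrak L$ is the derived zero fiber of $ge-e$ on $G\times E$. Put $\widetilde{\mathfrak L}=\mathfrak L\times_E\widetilde E$ and consider
$$Z\xleftarrow{\ h\ }\widetilde{\mathfrak L}\xrightarrow{\ \pi'\ }\mathfrak L,\qquad h(g,z)=(gz,z).$$
The map $h$ is quasi-smooth and $\pi'$ is proper. Loops with several marked points lifted to $\mathcal Y$ give the standard augmentation of the cyclic bar construction [BFN, BNP]. We perform it over $B\mathbb C^*$. It yields a $\mathrm{Rep}\,G$-linear functor
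$$\tau\colon\mathrm{Tr}(\mathcal A)\to D^b\mathrm{Coh}^{G\times\mathbb C^*}(\mathfrak L),\qquad\tau(\mathrm{Tr}\,A)=\pi'_*h^*A.$$
By base change, its composite with $\mathrm{Tr}(\delta_*)$ is pushforward from the loop space $\mathfrak L_B/B$ of $\mathcal Y$.

For $GL_n$ the equations can be linearized. Put $a=g-1$ and multiply $gXg^{-1}-X$ on the right by $g$. The equations become $a\cdot e=([a,X],av)$, so
$$\mathcal O(\mathfrak L)=\mathbb C[E][a][\det(1+a)^{-1}]\otimes\wedge(E^*),\qquad d\eta=a\cdot e,$$
where $\eta$ denotes the odd generators. The same formula with $a\in\mathfrak b$, and $E_B$ in place of $E$, describes $\mathfrak L_B$.

### 5.2. Koszul duality

In $\mathcal S\otimes_{\mathbb C[E]}\mathcal O(\mathfrak L)$, the invariant element
$$\kappa=\langle p,\eta\rangle+\langle\zeta,a\rangle$$
has bidegree $(0,1)$. It is odd, so $\kappa^2=0$, and $d\kappa=0$ by the definition of $\mu$. For a bounded below equivariant dg $\mathcal O(\mathfrak L)$-module $N$, define the dg $\mathcal S$-module
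$$\Psi'(N)=(\mathcal S\otimes_{\mathbb C[E]}N,\ d+\kappa).$$
The filtration by degree in $p,\zeta$ is finite in each cohomological degree, so $\Psi'$ preserves quasi-isomorphisms.

Let $\chi$ be the character $\det V^{-1}$, placed in bidegree $(n(n+1),-n)$. Define $\Psi(N)\in\mathrm{Ind}\,\mathcal D$ as the restriction of $\Psi'(N)\otimes\chi^{-1}$ to the stable locus. The functor $\Psi$ is $\mathrm{Rep}\,G$-linear.

**Lemma 5.1.** *The functor $\Psi\tau$ descends to a $\mathrm{Rep}\,G$-linear functor $\mathcal F\colon\mathrm{Tr}(\mathcal H)\to\mathrm{Ind}\,\mathcal D$.*

*Proof.* The complex $\Psi'(N)$ is the complex of maps to $N$ from the Koszul–Tate resolution of $\mathcal O_{\{1\}\times E}$. The variables $p$ act as the cohomology operators. So its cohomology is supported in $SS(N)\cap\{g=1\}$. Our change of equations is the identity at $g=1$.

The schemes $Z,\widetilde{\mathfrak L},\mathfrak L$ are zero fibers of compatible $E$-valued maps, so $h$ and $\pi'$ are the identity on covectors. Hence each point $(1,e,p)$ of $SS(\pi'_*h^*A)$ comes from a point $(z,z,p)$ of $SS(A)$ with $\pi(z)=e$. Thus $\Psi\tau(\mathrm{Tr}\,A)=0$ for $A\in\mathcal I$.

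Each term $\mathcal Q^{\otimes k}$ of the cyclic bar construction is the quotient of $\mathcal A^{\otimes k}$ by the tensors with a factor in $\mathcal I$. Since $\mathcal I$ is an ideal, $\Psi\tau$ kills these tensors, and so it descends. ∎

### 5.3. Objects on the diagonal

**Proposition 5.2.** *Naturally in $\mathcal V\in\mathrm{Perf}(\mathcal Y)$, we have $\mathcal F(\delta_*\mathcal V)\simeq\nu_*(\mathcal V|_{\mathrm{FHilb}})$.*

*Proof.* We have $\tau(\mathrm{Tr}\,\delta_*\mathcal V)=R\mathrm{Ind}_B^G(\mathcal O(\mathfrak L_B)\otimes_{\mathbb C[E_B]}\mathcal V)$. The algebra $\mathcal S|_{E_B}$ is semifree over its dg subalgebra
$$\mathcal S_B=\mathbb C[E_B]\otimes\mathrm{Sym}(E_B)\otimes\wedge(\mathfrak b),$$
and on $\mathfrak L_B$ the element $\kappa$ involves only this subalgebra. The projection formula gives
$$\Psi'\tau(\mathrm{Tr}\,\delta_*\mathcal V)\simeq R\mathrm{Ind}_B^G\big(\mathcal S|_{E_B}\otimes_{\mathcal S_B}P\otimes_{\mathbb C[E_B]}\mathcal V\big),$$
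where $P=(\mathcal S_B\otimes_{\mathbb C[E_B]}\mathcal O(\mathfrak L_B),\,d+\kappa)$. We claim that $P\simeq\mathbb C[E_B]\otimes\chi$ as an equivariant $\mathcal S_B$-module, with $p,\zeta$ acting by zero. Since $\mathcal S|_{E_B}\otimes_{\mathcal S_B}\mathbb C[E_B]=\mathcal S'$, the claim implies the proposition.

Filter $P$ by the number of odd variables minus the cohomological degree. This filtration is finite in each degree. The term $\kappa$ preserves the index, and $d$ lowers it by two. With the differential $\kappa$ alone, $P$ is the Koszul cochain complex of the regular sequence $(p,a)$. So $H^*(P)$ is free of rank one over $\mathbb C[E_B]$, with the weight and bidegree of the product of all the $\eta$ and $\zeta$. This product has weight $\det E_B^*\otimes\det\mathfrak b=\det V^{-1}$ and bidegree $(n(n+1),-n)$. It spans $\chi$.

The same computation shows that the submodule $P'\subset P$ in which $\det(1+a)$ is not inverted is quasi-isomorphic to $P$. It has an extra grading preserved by the differential, with $p,\zeta$ in degree $1$ and $a,\eta$ in degree $-1$. Its cohomology lies in extra degree $-n$. The algebra $\mathcal S_B$ lies in nonnegative extra degrees, with $\mathbb C[E_B]$ in degree zero. Hence
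$$P'\hookleftarrow P'_{\ge-n}\twoheadrightarrow P'_{-n}$$
are quasi-isomorphisms of $\mathcal S_B$-modules. The last term is a complex of $\mathbb C[E_B]$-modules with a single cohomology group. This proves the claim. ∎

### 5.4. Hochschild cohomology

Let $C=E^\circ/G\subset\mathrm{Hilb}$ be the Hilbert scheme of the line $y=0$. It is the zero locus of the regular section $Yv$ of $\mathcal T$. Its structure sheaf is the restriction of the $\mathcal S$-module $\mathbb C[E]$.

**Lemma 5.3.** *Naturally in $M\in\mathcal H$,*
$$R\Gamma(\mathcal F(M)\otimes\mathcal O_C)\simeq(M\otimes^L_{R\otimes R}R)(2n)[-n]\simeq R\mathrm{Hom}_{R\otimes R}(R,M).$$
*For $M=\mathbf 1$, the subalgebra $\mathrm{HH}_*(R)\subset\mathrm{End}^*(\mathrm{Tr}\,\mathbf 1)$ acts faithfully on the cohomology of this complex.*

*Proof.* Setting $p=\zeta=0$ gives a natural map $\Psi'(N)\otimes^L_{\mathcal S}\mathbb C[E]\to N$. It is an isomorphism for $N=\mathcal O_{\{1\}\times E}$, because then $\Psi'(N)=\mathcal S$. Over $E^\circ$ this object generates all equivariant coherent complexes on $\mathfrak L$, since $E^\circ/G$ is an affine space. So the map is an isomorphism over $E^\circ$ for every coherent $N$.

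The function $\det(v,Xv,\dots,X^{n-1}v)$ has degree $n(n-1)$. It identifies $\chi^{-1}$ over $E^\circ$ with the shift $(2n)[-n]$. The invariant sections of $\pi'_*h^*\Phi M$ over $E^\circ$ are $M\otimes^L_{R\otimes R}R$. This proves the first isomorphism, and the second is the self-duality of the Koszul resolution of $R$.

For $M=\mathbf 1$ these sections are the functions on the loop space of $\mathrm{Spec}\,R$. By the description of $\tau\circ\mathrm{Tr}(\delta_*)$, the algebra $\mathrm{HH}_*(R)$ acts on them by the regular representation. ∎

### 5.5. Proof of Theorem 1.1

Part (a) is linearity with respect to $\det V$. Part (b) follows from Theorem 1.6, Proposition 5.2 and Lemma 2.5.

The objects $\mathrm{Tr}\,\mathbf 1$ and $\mathcal P_0$ generate $\mathrm{Tr}(\mathcal H)$ and $\mathcal D_0$. So $\mathcal F$ is an equivalence onto $\mathcal D_0$ once the algebra map
$$\mathrm{HH}_*(R)\rtimes S_n\to\mathrm{End}^*(\mathcal P_0)$$
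is bijective. By (T2) and Lemma 2.3, the two sides have the same finite dimension in each bidegree. It remains to prove injectivity.

Suppose the kernel is nonzero. Choose a nonzero element $b=\sum f_ww$ of it with the fewest terms. We may assume $f_1\ne0$. If $f_w\ne0$ for some $w\ne1$, pick $i$ with $w(i)\ne i$. Then $x_{w(i)}b-bx_i$ is a nonzero element of the kernel with fewer terms. Hence $b\in\mathrm{HH}_*(R)$, contradicting Lemma 5.3.

For (c), put $\Gamma_i(M)=R\Gamma(\mathcal F(M)\otimes\wedge^i\mathcal T^\vee)(2i)$. By (H2) and Lemma 2.3, $\Gamma_i(\mathbf 1)$ lies in cohomological degree zero. By (T1), so does $\Gamma_i(M)$ for every Soergel bimodule $M$.

The Koszul resolution of $\mathcal O_C$ has terms $\wedge^i(t\mathcal T^\vee)[i]$, which (1.1) turns into $\wedge^i\mathcal T^\vee(2i)[-i]$. By Lemma 5.3, $R\mathrm{Hom}_{R\otimes R}(R,M)$ therefore has a natural filtration with subquotients $\Gamma_i(M)[-i]$. The differentials of its spectral sequence lower $i$ and raise the cohomological degree, so they vanish. Thus $\Gamma_i\cong\mathrm{HH}^i$ as functors on $\mathrm{SBim}_n$, and hence on $\mathcal H$. ∎

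## 6. The center

We prove Theorem 1.2. Let $\mathrm{Vect}$ be the category of all graded complexes. We realize both $\mathcal Z(\mathcal H)$ and $\mathcal D$ inside
$$\mathcal M:=\mathrm{Fun}(\mathcal D_0,\mathrm{Vect})\simeq\mathrm{Fun}(\mathrm{Tr}(\mathcal H),\mathrm{Vect})\simeq\mathrm{Fun}_{\mathcal H\otimes\mathcal H^{\rm rev}}\big(\mathcal H,\mathrm{Fun}(\mathcal H,\mathrm{Vect})\big).$$
Let $\mathcal M_{\rm fg}$ consist of the functors $\phi$ for which $H^*\phi(\mathcal P_0)$ is finitely generated over $R$.

**Lemma 6.1.** *The assignment $A\mapsto R\Gamma\mathcal F(A\star-)$ is an equivalence $\mathcal Z(\mathcal H)\to\mathcal M_{\rm fg}$.*

*Proof.* The object $R\Gamma\in\mathcal M$ gives a bimodule functor $\mathcal H\to\mathrm{Fun}(\mathcal H,\mathrm{Vect})$. By Theorem 1.1(c) with $i=0$, it sends $A$ to $\mathrm{Hom}(\mathbf 1,A\star-)$. Since $\mathcal H$ has duals, it extends to an equivalence of bimodules $\mathrm{Ind}\,\mathcal H\simeq\mathrm{Fun}(\mathcal H,\mathrm{Vect})$. Hence $\mathcal M$ is the center of $\mathrm{Ind}\,\mathcal H$, and $\mathcal Z(\mathcal H)$ consists of the objects whose underlying object $A$ is compact.

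By (2.1), $A$ has a finite filtration with subquotients $\mathrm{Hom}(\Delta_w,A)\otimes_R\nabla_w$. Since $R$ is regular, $A$ is compact exactly when $\mathrm{Hom}^*(\mathbf 1,A\star M)$ is finitely generated over $R^{S_n}$ for every Soergel bimodule $M$. For central $A$ this is an $R^{S_n}$-linear functor of $\mathrm{Tr}_0M$. By (T1) it suffices to test $M=\mathbf 1$. ∎

**Lemma 6.2.** *The assignment $\mathcal E\mapsto R\Gamma(\mathcal E\otimes-)$ is an equivalence $\mathcal D\to\mathcal M_{\rm fg}$.*

*Proof.* Duality identifies $\mathcal M$ with $\mathrm{Ind}\,\mathcal D_0$, and our functor with local cohomology along $\mathrm{Hilb}_0$. This locus is cut out by the elementary symmetric polynomials $f_1,\dots,f_n$ in $\mathbf y$. On endomorphisms of the generator $\mathcal P^\vee$, the functor is therefore
$$\mathrm{End}(\mathcal P^\vee)\to\varprojlim_k\ \mathrm{End}(\mathcal P^\vee)/(f_1^k,\dots,f_n^k).$$
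The $y_i$ have cohomological degree $2$, so this is an isomorphism in each bidegree. Thus the functor is fully faithful.

The category $\mathcal M$ is also the category of modules over $\mathbf A=\mathrm{End}(\mathcal P_0)$. This algebra has cohomology in nonpositive degrees, and $\mathcal P^\vee$ goes to the module $H^0\mathbf A=R\rtimes S_n$. An object of $\mathcal M_{\rm fg}$ is a finite extension of its cohomology modules. Each of these has a finite projective resolution over $R\rtimes S_n$. So $H^0\mathbf A$ generates $\mathcal M_{\rm fg}$. ∎

The two lemmas define $\mathcal G$ and give the formula of Theorem 1.2. By Theorem 1.1(a), $\mathrm{FT}^k$ and $\mathcal O(k)$ have the same image in $\mathcal M$. The powers of the ample bundle $\mathcal O(1)$ generate $\mathcal D$, which proves the last assertion. ∎

## 7. Jucys–Murphy braids

Let $n\ge3$. The line bundle $\Omega=\mathcal L_3\mathcal L_2^{-1}$ is the relative cotangent bundle of the $\mathbb P^1$-fibration of $\mathrm{Fl}$ that forgets $F_2$. Let $H\subset\mathcal Y$ be the divisor $x_2=x_3$. Under Theorem 1.6,
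$$U:=\delta_*(\Omega|_H)\simeq L_3L_2^{-1}K.$$
Let $W$ be the space of morphisms $\mathbf 1\to U[1]$ of bidegree zero in $\mathcal H$.

In $\mathcal A$, conjugation by $\mathcal L_2$ is tensoring with the line bundle $\mathcal L_2\otimes\mathcal L_2'^{-1}$. This bundle is canonically trivial on the diagonal. So conjugation fixes the functor $\delta_*$, and it induces a linear automorphism $\gamma$ of $W$.

### 7.1. Conjugation is not semisimple

**Proposition 7.1.** *There are $\xi,c\in W$ with $c\ne0$, $\gamma c=c$ and $\gamma\xi=\xi+c$.*

*Proof.* By (3.1), $\mathcal J_2/\mathcal J_2^2=U$. Let $\xi$ be the class of the first infinitesimal neighborhood of the diagonal in $Z^2$:
$$0\to U\to\mathcal O_{Z^2}/\mathcal J_2^2\to\mathbf 1\to0.$$
On this neighborhood, $\mathcal L_2\otimes\mathcal L_2'^{-1}$ is obtained by regluing the structure sheaf by a cocycle with values in $1+\mathcal J_2/\mathcal J_2^2$. Let $c_0\in H^1(\mathcal Y,\Omega|_H)$ be its class. Up to sign, $c_0$ is the image of the relative Atiyah class of $\mathcal L_2$ in $H^1(\mathrm{Fl}/G,\Omega)$. Put $c=\delta_*c_0$. Regluing adds $c$ to the extension class, so $\gamma\xi=\xi+c$. Since $c$ comes from $\delta_*$, we have $\gamma c=c$.

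We must show that $c$ survives in the stable quotient. By Proposition 5.2, $R\Gamma\mathcal F(c)$ sends $1\in H^0(\mathrm{FHilb},\mathcal O)$ to the pullback of $c_0$. Let $\mathfrak m=(x,y)$, and consider the curve $\mathbb P^1\subset\mathrm{FHilb}$ of flags
$$\mathfrak m\supset I_2\supset\mathfrak m^2\supset I_4\supset\dots\supset I_n,$$
where $I_2$ varies and the remaining ideals are fixed and monomial. On this curve $x_2-x_3$ vanishes, so $\Omega|_H$ pulls back to $\Omega_{\mathbb P^1}\oplus\Omega_{\mathbb P^1}[1]$. The class $c_0$ pulls back to $\pm c_1(\mathcal O_{\mathbb P^1}(1))$ in the first summand, and this is nonzero. ∎

For $f\in W$, define $N_f$ by the triangle $U\to N_f\xrightarrow{\rho_f}\mathbf 1\xrightarrow{f}U[1]$.

**Lemma 7.2.** *If $L_2\star N_f\simeq N_f\star L_2$, then $\gamma f\in\mathbb Cf$.*

*Proof.* By Theorem 1.1 and Lemma 2.4(b),
$$\mathrm{Hom}^*(L_3L_2^{-1},\mathbf 1)\cong\mathrm{Hom}^*(\mathbf 1,L_2).$$
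Since $L_2\simeq(\underline{B_1(-1)}\to B_1(1)\to R(2))$, the right side vanishes in negative cohomological degrees and equals $R(-2)$ in degree zero. It follows that there is no nonzero map $U\to\mathbf 1$ of bidegree zero. Also, the bidegree zero endomorphisms of $\mathbf 1$ and of $U$ are scalars, since $\mathrm{End}^*(U)=\mathrm{End}^*(K)$.

Put $f'=\gamma f$. The hypothesis gives an isomorphism $\phi\colon N_f\to N_{f'}$. The map $\rho_{f'}\phi$ vanishes on $U$, so it equals $b\rho_f$ for a scalar $b$. If $b=0$, then $\rho_{f'}=0$ and $\mathbf 1$ is a summand of $U[1]$. This is impossible, because $x_2-x_3$ acts by zero on $U$. So $b\ne0$, and $f'\rho_f=b^{-1}f'\rho_{f'}\phi=0$. Hence $f'$ factors through $f$ and is a scalar multiple of it. ∎

### 7.2. Proof of Theorem 1.5

By Proposition 7.1, $\xi$ is not an eigenvector of $\gamma$. By Lemma 7.2, the object $N=N_\xi$ does not commute with $L_2$.

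Suppose that $\iota^*$ is as in the theorem and is full. Its source is symmetric monoidal, so every object in its image commutes with $L_2$. Since $H^*(\mathrm{FHilb},\mathcal O)=R$, fullness shows that $x_2-x_3$ is the image of a single morphism. Thus $U$ lies in the image of $\iota^*$.

By fullness again, $W$ is spanned by images $f$ of morphisms. For each of these, $N_f$ lies in the image of $\iota^*$, so $\gamma f\in\mathbb Cf$ by Lemma 7.2. Then $\gamma$ is diagonalizable, contradicting Proposition 7.1. ∎

## References

[ADS] N. Addington, W. Donovan, E. Segal, *The Pfaffian–Grassmannian equivalence revisited*, Algebr. Geom. 2 (2015).

[AG] D. Arinkin, D. Gaitsgory, *Singular support of coherent sheaves and the geometric Langlands conjecture*, Selecta Math. 21 (2015).

[BFN] D. Ben-Zvi, J. Francis, D. Nadler, *Integral transforms and Drinfeld centers in derived algebraic geometry*, J. Amer. Math. Soc. 23 (2010).

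[BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

[BNP] D. Ben-Zvi, D. Nadler, A. Preygel, *A spectral incarnation of affine character sheaves*, Compos. Math. 153 (2017).

[BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. ÉNS 45 (2012).

[Do] C. Dodd, *Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras*, arXiv:1108.4028.

[El] B. Elias, *Gaitsgory's central sheaves via the diagrammatic Hecke category*, arXiv:1811.06188.

[GHW] E. Gorsky, M. Hogancamp, P. Wedrich, *Derived traces of Soergel categories*, arXiv:2002.06110.

[Gi] V. Ginzburg, *Isospectral commuting variety, the Harish-Chandra D-module, and principal nilpotent pairs*, arXiv:1108.5367.

[GKRV] D. Gaitsgory, D. Kazhdan, N. Rozenblyum, Y. Varshavsky, *A toy model for the Drinfeld–Lafforgue shtuka construction*, Indag. Math. 33 (2022).

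[GN] E. Gorsky, A. Neguț, *Hecke categories, idempotents, and commuting stacks*, arXiv:2406.05215.

[GNR] E. Gorsky, A. Neguț, J. Rasmussen, *Flag Hilbert schemes, colored projectors and Khovanov–Rozansky homology*, arXiv:1608.07308.

[GP] M. Geck, G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford, 2000.

[Ha1] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[Ha2] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002).

[Hi] Y. Hirano, *Derived Knörrer periodicity and Orlov's theorem for gauged Landau–Ginzburg models*, Compos. Math. 153 (2017).

[HL] Q. P. Ho, P. Li, *Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\mathbb C^2$*, Geom. Topol. 29 (2025).

[LMRSW] Y. L. Liu, A. Mazel-Gee, D. Reutter, C. Stroppel, P. Wedrich, *A braided monoidal $(\infty,2)$-category of Soergel bimodules*, arXiv:2401.02956.

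[LW] N. Libedinsky, G. Williamson, *Standard objects in 2-braid groups*, Proc. London Math. Soc. 109 (2014).

[MR] I. Mirković, S. Riche, *Linear Koszul duality*, Compos. Math. 146 (2010).

[Na] H. Nakajima, *Lectures on Hilbert schemes of points on surfaces*, Amer. Math. Soc., 1999.

[OR1] A. Oblomkov, L. Rozansky, *Knot homology and sheaves on the Hilbert scheme of points on the plane*, Selecta Math. 24 (2018).

[OR2] A. Oblomkov, L. Rozansky, *Categorical Chern character and braid groups*, arXiv:1811.03257.

[OR3] A. Oblomkov, L. Rozansky, *Soergel bimodules and matrix factorizations*, arXiv:2010.14546.

[Ri] S. Riche, *Geometric braid group action on derived categories of coherent sheaves*, Represent. Theory 12 (2008).

[To] Y. Toda, *Categorical Donaldson–Thomas theory for local surfaces*, arXiv:1907.09076.

[Tol] K. Tolmachov, *Towards a functor between affine and finite Hecke categories in type A*, Ph.D. thesis, MIT, 2018.
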